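\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.3cm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand\Z{\mathbb Z}
\newcommand\R{\mathbb R}
\newcommand\eps{\varepsilon}

\begin{document}

\title{Almost sure existence of eigenvalues for the Rudin--Shapiro Hamiltonian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the discrete Schr\"odinger operator whose potential is the two-valued Rudin--Shapiro sequence. For Lebesgue almost every large coupling, almost every operator in the hull has infinitely many eigenvalues. The corresponding eigenfunctions decay stretched-exponentially, and their localization centres have positive density. In particular, the spectrum of this model is almost surely not purely singular continuous.
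\end{abstract}

\maketitle

\section{Introduction}

The Rudin--Shapiro substitution is
$$
\varsigma:\quad A\mapsto AB,\quad B\mapsto AC,\quad C\mapsto DB,\quad D\mapsto DC .
$$
Let $\Omega\subset\{A,B,C,D\}^\Z$ be its subshift and $\nu$ the unique invariant probability measure. Put $V_\omega(n)=1$ if $\omega_n\in\{A,B\}$ and $V_\omega(n)=-1$ otherwise. Applied to $\varsigma^\infty(A)$, this rule gives the classical Rudin--Shapiro sequence. The \emph{Rudin--Shapiro Hamiltonian} acts on $\ell^2(\Z)$ by
$$
(H_{\lambda,\omega}\psi)_n=\psi_{n+1}+\psi_{n-1}+\lambda V_\omega(n)\psi_n .
$$

\subsection{Literature and background}

For an aperiodic potential generated by a primitive substitution, the spectrum has zero Lebesgue measure and the Lyapunov exponent vanishes on it \cite{Le,LTWW}; see also \cite{BG}. The spectral type is therefore decided by the eigenvalue problem. Eigenvalues have been excluded in many cases, using either repetitions or palindromes in the potential \cite{DKL,HKS,D00}. See \cite{HP} for recent results of this kind on codings of rotations. Damanik \cite[Section 8]{D17} asks whether all primitive substitution Hamiltonians have purely singular continuous spectrum.

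The Rudin--Shapiro potential is the standard example to which these methods do not apply. In particular, it contains no long palindromes \cite{Al}. Its eigenvalue problem is singled out in \cite[Section 9.4]{D00}. On the basis of numerical computations, Dulea, Johansson and Riklund \cite{DJR} conjectured that localization is generic in this model. They also found extended states at special couplings. We know of no published proof that the model has point spectrum on a set of positive $\nu$-measure.

\subsection{Main results}

\begin{thm}\label{main}
There is $\lambda_*>0$ such that, for Lebesgue almost every $\lambda$ with $|\lambda|>\lambda_*$, the following holds with some constants $L,\eta>0$. For $\nu$-almost every $\omega$ there is a set $Z_\omega\subset\Z$ of positive density, and for each $x\in Z_\omega$ there is a normalized eigenfunction $\psi^x$ of $H_{\lambda,\omega}$ with
\begin{equation}\label{decay}
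|\psi^x(y)|\le L\exp\big(-\eta|y-x|^{1/1000}\big),\qquad y\in\Z .
\end{equation}
In particular, $H_{\lambda,\omega}$ has infinitely many eigenvalues.
\end{thm}

\begin{cor}\label{cor}
For these $\lambda$, the closure of the set of eigenvalues is almost surely a fixed nonempty Cantor set. If $\Pi_\omega$ is the projection onto the pure point subspace, then $\int\langle\delta_0,\Pi_\omega\delta_0\rangle\,d\nu>0$.
\end{cor}

\begin{rem}
(i) Thus the question of \cite{D17} has a negative answer for the classical two-valued Rudin--Shapiro model, and even the almost sure absence of eigenvalues fails.

(ii) We do not prove that the spectrum is \emph{pure} point, and we do not treat small couplings. So the conjecture of \cite{DJR} is confirmed only for a positive fraction of the states. The exponent $1/1000$ is not optimized.
\end{rem}

\subsection{Ideas of the proof}

We follow one resonance through the hierarchy of blocks $\varsigma^k(X)$. The position of the resonance is coded by an itinerary in three moves $P,Q,R$, which are independent under $\nu$. At each step the transfer matrices of the blocks are close to rank one, and their sizes are described by a vector $v_n\in\R^5$. Up to a tiny error, $v_{n+1}$ is obtained from $v_n$ by a piecewise linear map with integer coefficients. This description holds, and yields an eigenfunction, as long as $v_n$ stays away from finitely many hyperplanes.

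The difficulty is that one parameter $\lambda$ must be used to avoid these hyperplanes at all times. We combine three facts. First, the linear branch used at a step is usually determined by the last few moves, so an itinerary has at most $2^{0.103n}$ branch sequences. Second, the product of $n$ matrices is divisible by a power of $2$ exceeding $2^{0.215n}$. Third, the coupling traces a nondegenerate curve in $\R^5$. Since $2\cdot0.103<0.215$, quantitative nondivergence then shows that few couplings are lost at time $n$.

Several tools come from earlier work. Decimation at strong coupling was introduced for the Fibonacci chain in \cite{KKL,NN}. Following one resonance while excluding parameters is familiar from \cite{Si,FSW}. Symbolically coded energies at which the block transfer matrices are asymptotically of rank one were constructed for the Thue--Morse potential in \cite{LQY}. The use of nondivergence to control a linear form together with its derivatives follows \cite{KM,BKM}.

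\smallskip

We write $X\lesssim Y$ or $X=O(Y)$ if $|X|\le L|Y|$, and $X\asymp Y$ if also $Y\lesssim X$. The constants $L,\eta>0$ may change from line to line. Once a small $\eps$ is fixed, $X\simeq Y$ means $X/Y=1+O(\eps)$.

Section \ref{s2} sets up the notation. In Section \ref{s3} we carry out one step and construct eigenfunctions. Section \ref{s4} studies the piecewise linear maps, and Section \ref{s5} provides the starting point. Theorem \ref{main} and Corollary \ref{cor} are proved in Section \ref{s6}.

\section{Preliminaries}\label{s2}

In this section we define the moves, the parameters of a block, and the states on which the induction runs.

\subsection{Turns and moves}

Each $\omega\in\Omega$ splits uniquely into blocks $\varsigma^k(X)$ of level $k$ \cite{Qu}. We denote such a block by $X$. A bond between consecutive blocks $X,Y$ is a \emph{vertex}, and $XY$ is its \emph{turn}. The turns $AB,AC,DB,DC$ are \emph{inner}, and $BA,BD,CA,CD$ are \emph{outer}. An inner turn is a block of level $k+1$. An outer turn extends to exactly two turns of level $k+1$, one inner and one outer. It follows that each turn of level $k$ occurs at a given bond with probability $2^{-k-3}$.

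The \emph{mirror} reads a sequence of blocks backwards and renames them by
$$
\pi:\quad B\to A,\quad D\to B,\quad C\to D,\quad A\to C .
$$
The substitution intertwines this operation with the analogous one for $\pi^{-1}$, in both orders. Hence the mirror preserves $\Omega$ and $\nu$; compare \cite{BRY}. We use it only for relabelling: each block keeps its own transfer matrix.

Mark a vertex with turn $CA$ or $AB$. A \emph{move} marks a vertex of a higher level, shown by a bar:
$$
\begin{array}{c|l|l|c}
\text{move}&\text{old turn}&\text{new turn}&\text{then mirror?}\\ \hline
R&CA&AC|AB\ \text{ or }\ DC|AC&\text{yes}\\
P&AB,\text{ preceded by }C&DCAC|ABAC\ \text{ or }\ ABAC|ABDB&\text{no}\\
Q&AB,\text{ preceded by }B&ABDB|ABAC\ \text{ or }\ DCDB|ABDB&\text{yes}
\end{array}
$$
For $R$ the marked bond does not change. For $P$ and $Q$ the old turn is the beginning of the block to the right of the bar. In each row the first alternative is now called $CA$ and the second $AB$, so we can iterate.

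We obtain marked vertices $x_n$ and an \emph{itinerary} $w_0w_1\cdots$. Since all turns of a level are equally likely, $w_1,w_2,\dots$ are independent given $w_0$, and equal $P,Q,R$ with probabilities $\frac14,\frac14,\frac12$. Let $\Lambda_n$ be the union of the two blocks adjacent to $x_n$. Then $\Lambda_{n+1}$ extends $\Lambda_n$ on both sides, and $|\Lambda_n|\lesssim4^n$.

\subsection{Ports and weights}

At a vertex $(n,n+1)$ we describe a solution of $H\psi=E\psi$ by $(u,f)^t=G(\psi_n,\psi_{n+1})^t$. Here $G\in \mathrm{SL}_2$ does not depend on $E$ and is real for real $\lambda$. We use one $G$ for all inner vertices and one for all outer vertices. The values at the two ends of a block $X$ are related by
$$
f=\ell_Xu+q_Xu',\qquad f'=r_Xu'-q_Xu .
$$
We call $\ell_X,r_X$ the \emph{ports} and $\tau_X=q_X^2$ the \emph{weight} of $X$. The same definitions apply to words. Put $[XY]=[X,Y]=r_X-\ell_Y$. At the vertex between $X$ and $Y$ we have $[XY]u_1=q_Xu_0+q_Yu_2$, where $u_0,u_2$ are the values at the far ends. Hence
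\begin{equation}\label{concat}
\ell_{XY}=\ell_X+\frac{\tau_X}{[XY]},\qquad r_{XY}=r_Y-\frac{\tau_Y}{[XY]},\qquad \tau_{XY}=\frac{\tau_X\tau_Y}{[XY]^2}.
\end{equation}
The mirror replaces $f,\ell_X,r_X$ by $-f,-r_X,-\ell_X$, which preserves all these formulas.

For real $\lambda$ and $E$, Green's identity gives
\begin{equation}\label{green}
\|\psi\|_X^2=-\dot\ell_Xu^2-2\dot q_Xuu'+\dot r_Xu'^2 ,
\end{equation}
where the dot denotes $\partial_E$. In particular $\dot\ell_X\le0\le\dot r_X$.

\subsection{States}

The constants $\eta_0\le1/10$ and $L_0$ below are fixed in Lemma \ref{entry}. A \emph{type} is a pair of turns $(T;T')$. The types $(CA;AB)$ and $(AB;CA)$ are \emph{regular}, and $(CA;AC)$ and $(AB;BA)$ are \emph{exceptional}. The marked turn is always $T$.

For $\lambda\in\mathbb C$, a \emph{state} consists of a level, the matrices $G$, a type, a number $\delta\neq0$, and a holomorphic function $E(t)$ on $|t|<\eta_0|\delta|$. We require that, at the energy $E(t)$, the ports and weights are holomorphic in $t$ and satisfy the following.
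\begin{enumerate}
\item[(S1)] $[T]=t$, and $[T']=\delta$ at $t=0$.
\item[(S2)] Each weight, and each $[XY]$ with $XY\ne T$, is nonzero at $t=0$ and differs from that value by at most half its modulus.
\item[(S3)] All ports have modulus at most $L_0$. At $t=0$, the triples $(\ell_B,\ell_C,r_D)$ and $(r_B,r_C,\ell_D)$ each have mutual distances at least $1/L_0$.
\end{enumerate}
For real $\lambda$, the function $E(t)$ is to be real for real $t$.

For a triple $(\xi_1,\xi_2,\xi_3)$ put $\kappa(\xi_1)=|\xi_1-\xi_2||\xi_1-\xi_3|/|\xi_2-\xi_3|$, and cyclically. Then
\begin{equation}\label{kappa}
|\xi_1-\xi_2|^2=\kappa(\xi_1)\kappa(\xi_2),\qquad \Big|\frac1{\xi_1-\xi_2}-\frac1{\xi_1-\xi_3}\Big|=\frac1{\kappa(\xi_1)} .
\end{equation}
This defines $\kappa\asymp1$ for the six ports in (S3). Each port of $A$ receives the $\kappa$ of the port that it meets in $T$ or $T'$. The \emph{exponent} of a word $W$ is $-\log\big(|\tau_W|/(\kappa(\ell_W)\kappa(r_W))\big)$ at $t=0$. Let $a,b,c,d$ be the exponents of $A,B,C,D$. Define $z$ by $|\delta|=\kappa e^{-z}$, with the $\kappa$ of the ports of $T'$. The \emph{vector} of the state is $v=(a,b,c,d,z)$.

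Put $\rho=|\delta|$ for the four ports occurring in $T$ and $T'$, and $\rho=1$ for the others. The \emph{smallness forms} of a type are $z$ together with
$$
\begin{array}{ll}
a-2z,\ b-z,\ c-z,\ d&\text{for regular types},\\
a-2z,\ b,\ c-2z,\ d&\text{for }(CA;AC),\\
a-2z,\ b-2z,\ c,\ d&\text{for }(AB;BA).
\end{array}
$$
If they are all at least $\log(1/\eps)$, then $\delta\lesssim\eps$ and $\tau_X\lesssim\eps\rho(\ell_X)\rho(r_X)$. The \emph{amplitude} of a solution at a port is $\rho|u|^2$.

\begin{lemma}\label{basic}
Let the smallness forms be at least $\log(1/\eps)$, with $\eps$ small. Let $W=X_1\cdots X_k$, $2\le k\le4$, be a word not containing $T$.

{\rm(i)} We have $\tau_W\simeq\prod\tau_{X_i}\big/\prod[X_iX_{i+1}]^2$ and $\ell_W-\ell_{X_1}\simeq\tau_{X_1}/[X_1X_2]\lesssim\eps\rho(\ell_{X_1})$, and symmetrically for $r_W$. The exponent of $W$ is the sum of those of its letters, minus $2z$ for each occurrence of $T'$, up to $O(\eps)$.

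{\rm(ii)} If $t\lesssim\eps\delta$, the quantities in {\rm(S2)} are $\simeq$ their values at $t=0$, and the ports are within $O(\eps)$ of theirs.

{\rm(iii)} The amplitudes at interior vertices of $W$ are $\lesssim\eps$ times the sum of the two end amplitudes.

{\rm(iv)} Let $\lambda,t$ be real with $|t|\le\eta_0|\delta|/2$, and put $\dot t=1/E'(t)$. Then $\|\psi\|_X^2\lesssim\dot t/|\delta|$ times the sum of the end amplitudes of $X$. On the two blocks of $T$, the solution with $u=1$ in the middle and $u=0$ at the ends has squared norm $\dot t$.
\end{lemma}

\begin{proof}
For $XY\neq T$ we have $[XY]\gtrsim\max\{\rho(r_X),\rho(\ell_Y)\}$. So (i) follows by induction from \eqref{concat} and \eqref{kappa}, and (iii) follows from $[XY]u_1=q_Xu_0+q_Yu_2$. Part (ii) is Cauchy's estimate.

For (iv), the signs in \eqref{green} show that the derivative of a port is bounded by that of any $[XY]$ containing it. By Cauchy's estimate it is therefore $\lesssim\dot t\rho/|\delta|$. Now use that the form \eqref{green} is nonnegative.
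\end{proof}

\section{One step; construction of eigenfunctions}\label{s3}

In this section we compute the effect of a move on a state, and show that an infinite sequence of states yields an eigenfunction.

\subsection{The effect of a move}

Consider the following table.
{\small
$$
\begin{array}{c|c|c|l|l}
&\text{type}&\text{move}&\text{new vector }v'&\text{extra forms}\\ \hline
1&(CA;AB)&R&(a+c,\ c+d,\ a+b-2z,\ b+d,\ \min\{a-z,c\})&|a-z-c|\\
2&(AB;CA)&P&(b+c+2z,\ 2b+d-a+2z,\ a+2c+d-2z,&b-a+z,\\
&&&\qquad b+c+2d,\ b-a+2z)&2a+c-b-3z\\
3&(AB;CA)&Q&(2b+d-a,\ b+c+2d,\ b+c,\ a+2c+d-2z,\ b-a)&\\
4&(AB;CA)&Q&(a+d,\ b+c+2d,\ b+c,\ a+2c+d-2z,\ a-b)&b-a+z\\
5&(AB;CA)&Q&(b+d,\ a+c+2d,\ a+c,\ b+2c+d-2z,\ a-b)&b-a+z\\
6&(CA;AC)&R&(a+c-2z,\ c+d,\ a+b,\ b+d,\ c-z)&a-c\\
7&(AB;BA)&P&(b+c-2z,\ 2b+d-a,\ a+2c+d,\ b+c+2d,\ b-a-z)&\\
8&(AB;BA)&Q&(2b+d-a+2z,\ b+c+2d,\ b+c,\ a+2c+d,\ b-a+z)&b-a
\end{array}
$$}
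Row 3 is used if $b>a$. If $a>b$, we use row 4 when the new turn is $CA$ and row 5 when it is $AB$; the new type is then exceptional. In all other rows it is regular. The \emph{margin} $\mathfrak m$ of the step is the minimum of the old smallness forms at $v$, the new ones at $v'$, and the extra forms.

\begin{prop}\label{step}
If $\mathfrak m$ is large and $\eps=e^{-\mathfrak m}$, then for either choice of the new turn there is a new state with vector $v'+O(\eps)$. Its energies are old energies with $t\lesssim\eps\delta$. Up to order and sign, each new triple is within $O(\eps)$ of the old $(r_B,r_C,\ell_D)$ or of $(1,-1,0)$. Moreover:

{\rm(i)} The new state depends holomorphically on $\lambda$ if the old one does. In row 5 this is asserted on discs centred on $\R$.

{\rm(ii)} In row 1, for real $\lambda$, the error is $\pm(1+o(1))e^{-|a-z-c|}\,\mathbf e_5+O(e^{-\mathfrak m'})$ as $\mathfrak m\to\infty$. Here $\mathbf e_5=(0,0,0,0,1)$, and $\mathfrak m'$ is the margin without the extra form.

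{\rm(iii)} In row 3, the vectors of the two possible new states differ by $O(e^{-(b-a)})$.
\end{prop}

The statement about triples shows that one constant $L_0$ serves for all steps, provided $\sum e^{-\mathfrak m}$ is small.

\begin{proof}
We keep the old matrix $G$ of the outer vertices at all new vertices, except in row 5. Let $t_1,t_2$ be the values of $[\,\cdot\,,\cdot\,]$ for the two alternatives of the move, in the order listed. The chosen one, $t_i$, will be the new parameter. Put $\Delta=t_2-t_1$. All equations below are solved by Rouch\'e's theorem, uniquely, which gives (i) and the reality condition.

\smallskip\noindent\emph{Rows 1 and 6.}
The new blocks do not contain $CA$, so Lemma \ref{basic} gives their ports and exponents. The mirror lists them in the order $AC,DC,AB,DB$. Next,
$$
t_1=t-\frac{\tau_C}{[AC]}-\frac{\tau_A}{[AB]},\qquad t_2=t-\frac{\tau_C}{[DC]}-\frac{\tau_A}{[AC]} .
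$$
Both equal $t+O(\eps\delta)$, so either is a coordinate near $t=0$. We have
$$
\Delta=\tau_A\Big(\frac1{[AB]}-\frac1{[AC]}\Big)+\tau_C\Big(\frac1{[AC]}-\frac1{[DC]}\Big).
$$
For $t\lesssim\eps\delta$, the first term has modulus $\simeq\kappa(r_C)e^{-(a-z)}$. By \eqref{kappa}, the second has modulus $\simeq\kappa(r_C)e^{-c}$ in row 1 and $\simeq\kappa(r_C)e^{-(c-z)}$ in row 6. The extra form separates the two terms, so $\Delta\simeq\mathrm{const}$. The unchosen alternative has value $t_i\pm\Delta$ and becomes $T'$. This gives (S1)--(S3), the value of $z'$, and (ii).

\smallskip\noindent\emph{The moves $P$ and $Q$.}
Put $Y=C$ for $P$ and $Y=B$ for $Q$. Put $(z_B,z_C)=(0,z)$ for the regular type and $(z,0)$ for the exceptional one, so that $[YA]\asymp e^{-z_Y}$. The words $W_1=BAC$, $W_2=BDB$, $DCAC$, $DCDB$ do not contain $AB$. Their exponents are, up to $O(\eps)$,
$$
a+b+c-2z_B,\qquad 2b+d,\qquad a+2c+d-2z_C,\qquad b+c+2d .
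$$
Put $s_j=[A,W_j]=t+O(\eps\delta)$. For $t\lesssim\eps\delta$,
$$
\sigma:=s_2-s_1=\tau_B\Big(\frac1{[B,AC]}-\frac1{[B,DB]}\Big),\qquad|\sigma|\simeq\kappa(r_A)e^{-(b-z_B)} ,
$$
and $\sigma\simeq\mathrm{const}$. By \eqref{concat},
$$
\ell_{AW_j}=\ell_A+\frac{\tau_A}{s_j},\qquad r_{AW_j}=r_{W_j}-\frac{\tau_{W_j}}{s_j},\qquad\tau_{AW_j}=\frac{\tau_A\tau_{W_j}}{s_j^2}.
$$
In every row $\tau_{W_j}\lesssim\eps\tau_A$. For $j=2$ this uses $2b+d-a\ge\mathfrak m$, which follows from $b-a+z>0$ in rows 2, 4, 5 and from $b>a$ in rows 3, 7, 8.

Let $s\lesssim\eps\delta$ be the value of $\tau_A/[YA]$ at $t=0$, and put $\zeta=1-s/s_i$. We work on $|\zeta|<1/2$. Since $\sigma/s\asymp e^{-(b-a-z_B+z_Y)}$, we have $\sigma\lesssim\eps s$ except in rows 4 and 5, where $s\lesssim\eps\sigma$. In both cases $s_1,s_2\gtrsim s$.

Write $t_j=r_j^*-\ell_A-\tau_A/s_j$, where $r_j^*$ is the right port of the block to the left of the bar. This block ends in $Y$, so $r_j^*=r_Y+O(\eps[YA])$. Therefore
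$$
t_i=[YA]\big(\zeta+O(\eps)\big),
$$
and $t_i$ is a coordinate. For $t_i\lesssim\eps[YA]$ we have $s_i\simeq s$.

\smallskip\noindent\emph{Rows 2, 3, 7 and 8.}
Here $s_1\simeq s_2\simeq s$. Both ports $\ell_{AW_j}$ lie within $O(\eps)$ of $r_Y$ and take over its $\kappa$. By \eqref{kappa}, the exponents of $AW_1$ and $AW_2$ are
$$
b+c-2z_B+2z_Y\qquad\text{and}\qquad 2b+d-a+2z_Y .
$$
Moreover $\Delta=\tau_A\sigma/(s_1s_2)+(r_2^*-r_1^*)$. The first term has modulus $\simeq\kappa(r_Y)e^{-z'}$, where $z'=b-a-z_B+2z_Y$. In particular it is $\lesssim\eps[YA]$.

To bound the second term, compare both $r_j^*$ with $r_{AC}$ if $Y=C$, and with $r_{DB}$ if $Y=B$. By \eqref{concat},
$$
r_2^*-r_1^*\lesssim
\begin{cases}
e^{-(a+c-z)}+e^{-(b+c-2z_B+z_C)},&Y=C,\\
e^{-(b+d)}+e^{-(2b+d-a+z_B)},&Y=B.
\end{cases}
$$
This is $\lesssim\eps e^{-z'}$. Indeed, for $Y=C$ the gains are $a+c-z$ and either $2a+c-b-3z$ (row 2) or at least $a'-2z'=2a+c-b$ (row 7). For $Y=B$ they are $a+d-z_B$ and $b+d$.

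We conclude as in row 1. For $Q$, the mirror lists the blocks in the order $ABDB$, $DCDB$, $ABAC$, $DCAC$.

In row 3 we have $[YA]\asymp1$. On a fixed small disc in $\zeta$, the new weights, the distances within the new triples, and $\Delta$ vary only by bounded factors. The zeros of $t_1$ and $t_2$ are $O(\Delta)$ apart, so Cauchy's estimate gives (iii).

\smallskip\noindent\emph{Rows 4 and 5.}
Put $y=a-b$, and let $j\ne i$ be the other index. Now $s_j\simeq\pm\sigma$. So $\ell_{AW_j}$ stays near $\ell_A$, and
$$
|\ell_{AW_j}-\ell_A|\simeq\kappa(r_C)e^{-y}.
$$
The right ports of $ABAC$ and $DCAC$ are within $O(\delta)=O(\eps e^{-y})$ of $\ell_A$. The exponent of $AW_j$ is $a-2b$ plus that of $W_j$. The block $AW_i$ is as in row 3.

If $i=1$, the turn $ABAC|ABDB$ has value $\asymp e^{-y}$ and becomes $T'=AC$ under the mirror. This is row 4.

If $i=2$, the blocks $ABDB,DCDB,ABAC,DCAC$ have exponents
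\begin{equation}\label{pre}
2b+d-a,\qquad b+c+2d,\qquad 2a-b+c,\qquad a+2c+d-2z .
\end{equation}
The two close ports are now $p=r_{DCAC}$ and $p'=\ell_{ABAC}$, and we must change coordinates at the new outer vertices. For $t_2\lesssim e^{-y}$, the old parameter varies by $O(\eps\delta e^{-y})$. Hence $p$ and $p'$ vary by $O(\eps e^{-y})$. Let $o$ and $\beta$ be the values of $(p+p')/2$ and $\pm(p-p')/2$ at $t_2=0$, with the sign making $\beta>0$ for real $\lambda$. Put
\begin{equation}\label{gauge}
(\tilde u,\tilde f)=\big((ou-f)/\sqrt\beta,\ \sqrt\beta\,u\big).
\end{equation}
A port $\xi$ at such a vertex becomes $g(\xi)=\beta/(o-\xi)$. The weight $\tau$ of its block becomes $g'(\xi)\tau$, and the opposite port moves by $-\tau/(o-\xi)$.

The new outer triple is $(\pm1,\mp1,0)+O(\eps)$, with values $2,2,\frac12$ of $\kappa$. By \eqref{kappa}, the first two exponents in \eqref{pre} increase by $y$ and the last two decrease by $y$. The turn $ABDB|DCDB$ has value of modulus $\simeq\frac12e^{-y}$, and becomes $T'=BA$ under the mirror. By the new smallness forms, the inner ports move by $O(\eps)$, and $t_2$ changes by $O(\eps e^{-y})$. So the modified $t_2$ is still a coordinate on the required disc. This is row 5.
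\end{proof}

\subsection{Eigenfunctions}

\begin{prop}\label{eigen}
Let $\lambda$ be real. Suppose that Proposition \ref{step} applies at every step of the itinerary of $\omega$, with margins at least $K_n$. Suppose that $K_n$ increases, $K_0$ is large and $\sum e^{-K_n}<\infty$. Then $H_{\lambda,\omega}$ has an eigenfunction with
\begin{equation}\label{tail}
\|\psi\|^2_{\Lambda_{n+1}\setminus\Lambda_n}\lesssim e^{-K_n}\|\psi\|^2_{\Lambda_n},\qquad n\ge0 .
\end{equation}
\end{prop}

\begin{proof}
Let $E_N$ be the energy of the $N$-th state at $t=0$. There is a nonzero solution $\psi^N$ with $u=0$ at both ends of $\Lambda_N$. For $n<N$ we use the notation of the $n$-th state, with primes for the next one, and put $\eps=e^{-K_n}$. Let $\mathcal A=|\delta|u(x_n)^2$ be the amplitude at $x_n$.

\smallskip\noindent{\bf Claim.} The amplitudes of $\psi^N$ at all other vertices of $\Lambda_{n+1}$ are $\lesssim\mathcal A$ with a small constant, and in fact $\lesssim\eps\mathcal A$.

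\smallskip
We use backward induction. At each end of $\Lambda_{n+1}$ we may then assume
\begin{equation}\label{ends}
\rho' u^2\lesssim\eps|\delta'|\,u(x_{n+1})^2 .
\end{equation}
For the move $R$ we have $x_{n+1}=x_n$ and $\delta'\lesssim\delta$. A port with $\rho'=|\delta'|$ comes from a port with $\rho=|\delta|$. So the end amplitudes are $\lesssim\eps\mathcal A$, and Lemma \ref{basic}(iii) covers the other vertices.

For $P$ and $Q$, \eqref{ends} gives $u^2\lesssim\eps u(x_{n+1})^2$ at both ends. In row 5 this remains true in the old coordinates, by \eqref{gauge}: the old value is $(\sqrt\beta\,\tilde u\pm q\,u(x_{n+1}))/(o-\xi)$, with $o-\xi\asymp1$. Since
$$
s_iu(x_n)=q_Au(x_{n+1})+q_{W_i}u(\text{right end})
$$
and $\tau_{W_i}\lesssim\eps\tau_A$, we get
$$
|[YA]|\,u(x_{n+1})^2\asymp|s|\,u(x_n)^2\lesssim\eps\mathcal A .
$$
The left side bounds the amplitudes at $x_{n+1}$. It also bounds those at the ends. This is clear if $[YA]\asymp1$, and if $[YA]\asymp\delta$ it follows as for $R$.

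The left block may be $AW_j$, which contains another copy of $AB$. There the same three-term relation, with $s_j\gtrsim s$, gives $u^2\lesssim\eps u(x_n)^2$. Lemma \ref{basic}(iii) covers the remaining vertices. The bound obtained at the ends of $\Lambda_n$ uses only that \eqref{ends} holds with a constant smaller than $1$ in place of $O(\eps)$. So the constants do not accumulate, and the Claim follows.

By the Claim and Lemma \ref{basic}(iv), $\psi^N$ satisfies \eqref{tail} for all $n<N$. Normalize it by $\|\psi^N\|_{\Lambda_0}=1$, and let $N\to\infty$ along a subsequence. The limit is a nonzero solution on $\Z$ satisfying \eqref{tail}, and it lies in $\ell^2$.
\end{proof}

\section{Dynamics of the vectors}\label{s4}

In this section we study the table of Section \ref{s3} with the errors omitted.

Let $P,Q$ be the matrices of rows 2 and 3. Let $R_+,R_-$ be the branches of row 1 with $z'=c$ and $z'=a-z$. They apply when $\Theta:=a-z-c$ is positive and negative, respectively.

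From now on we replace the vector of an exceptional state by $(a-2z,b,c,d,-z)$ for the type $(CA;AC)$, and by $(a-z,b-z,c-z,d+z,-z)$ for $(AB;BA)$. Then rows 4 and 5 both become $Q$, and rows 6--8 become
$$
R^*v=R_+v+z\,\mathbf e_5,\qquad P^*v=Pv-z(2,2,0,0,1),\qquad Q^*v=Qv-z(2,0,2,0,1).
$$
All these integer matrices are invertible over $\mathbb Q$. We write $M_n$ for the product of those used in the first $n$ steps.

\subsection{An invariant cone}

Let $\mathcal C$ be the cone where $z\ge0$ and the forms $F_1,\dots,F_{12}$ below are nonnegative. On $\mathcal C$ we have $a,b\ge2z$ and $d\ge c\ge z$.

\begin{lemma}\label{cone}
Along an orbit starting from a regular state in $\mathcal C$, all regular states lie in $\mathcal C$ and all margins are nonnegative.
\end{lemma}

\begin{proof}
The values after one move are as follows. For $R$ we list lower bounds, using $z\le\min\{a-z,c\}$.
{\small
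$$
\begin{array}{l|l|l|l}
&R&P&Q\\ \hline
F_1=a-2z&z&F_5+z&a+d\\
F_2=c-z&b-z&F_7+a+c&a+c\\
F_3=d-c&F_8+z&F_6+2z&F_7+2z\\
F_4=b-a+z&\min\{d-z,F_2+F_8\}&F_4+F_6+z&c+d\\
F_5=2a+c-b-3z&F_{10}+z&2F_5+F_9+2z&a+b\\
F_6=b+d-a-c&2F_8&2F_6+2z&2F_7+6z\\
F_7=a+c+d-b-4z&2F_4&2F_5+2F_7+4z&2F_5+4z\\
F_8=d-a+z&F_6+z&F_4+2d-z&F_9\\
F_9=a+2c-b-2z&F_{11}&F_5+F_7+F_9+a+c+z&F_{10}+a\\
F_{10}=b+c-d&F_1+c&b+c&F_4+b+d+z\\
F_{11}=a+2b-d-2z&F_7+4z&2b+2z&2b+4d+2z\\
F_{12}=b-2z&F_3&F_1+d&F_7+a+d+4z
\end{array}
$$}
Also $z'\ge0$, unless the move is $Q$ and $y=a-b>0$. In that case $y\le z$, because $F_4\ge0$. The smallness and extra forms of the exceptional state, read from rows 4 and 5, are then nonnegative, since $a,b,c,d\ge y$ and $d\ge c\ge z$. The next state has one of the vectors
\begin{align*}
R^*Qv&=(3b-a+c+d,\ a+b+3c+d-2z,\ a+b+c+3d,\\
&\hspace{5cm} a+b+3c+3d-2z,\ b+c-y),\\
P^*Qv&=(2b+2c+2d,\ 2a+4c+4d-2z,\ 2a+2b+4c+2d-2z,\\
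&\hspace{5cm} 2a+2b+6c+4d-4z,\ c+d),\\
Q^*Qv&=(2a+2y+4c+4d-2z,\ 2a+2b+6c+4d-4z,\ 2a+2c+2d,\\
&\hspace{5cm} 2a+2b+4c+2d-2z,\ 2y+c+d).
\end{align*}
On these vectors the forms take the values
{\small
$$
\begin{array}{l|l|l|l}
&R^*Q&P^*Q&Q^*Q\\ \hline
F_1&y+d-c&2b&2b+2c+2d-2z\\
F_2&a+y+3d&2a+2b+3c+d-2z&2b+c+d\\
F_3&2c-2z&2c+2d-2z&2b+2c-2z\\
F_4&a+3c-2z&2y+3c+3d-2z&2b+3c+d-2z\\
F_5&a-3c+4d+2z&F_{10}+5b&2a+c+3d\\
F_6&2y+4c-4z&2y+4c+4d-4z&4b-2y+4c-4z\\
F_7&4y-2c+6d&2a+6b+4c-4z&4b-2y\\
F_8&a+3c+2d-2z&2a+5c+3d-4z&F_{10}+b\\
F_9&2a-2c+6d+2z&2a+6b+4c-2z&2a+2d+2z\\
F_{10}&a+b+c+d&2a+2c+2d&2a+4c+4d-2z\\
F_{11}&2a+2c-2z&2a+2c+4d&2a+4b+10c+8d-8z\\
F_{12}&3y+c+d-2z&2a+2c+2d-2z&4b-2y+4c+2d-4z
\end{array}
$$}
All entries are nonnegative. The margin forms of a regular state are nonnegative on $\mathcal C$, which finishes the proof.
\end{proof}

\subsection{Counting branches}

At a regular state, the branch of $R$ depends on the sign of $\Theta$, and that of $Q$ on the sign of $b-a$. Call a move \emph{ambiguous} if it is the last letter of one of the patterns
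$$
QRQ,\qquad RRPRR,\qquad QRPRR,\qquad PRRRR,\qquad RRRRR .
$$

\begin{lemma}\label{branch}
Consider an orbit as in Lemma \ref{cone}, with nonzero margins, whose first five steps use row 3. At every later move that is not ambiguous, the branch is determined by the itinerary and the earlier branches. An exceptional state can occur only after the pattern $QRQ$.
\end{lemma}

\begin{proof}
Direct substitution gives
\begin{gather*}
\Theta(R_+v)=-F_{12},\qquad \Theta(R_-R_+v)=b+c-d-2z,\\
\Theta(R_-R_-v)=3a+b-2c-d-5z,\qquad\Theta(R_-Pv)=c-a,\\
(c-a)(R_\pm v)=b-c-2z,\qquad(b-a)(R_\pm v)=d-a,\qquad(d-a)(R_\pm v)=F_6 .
\end{gather*}
The following forms are nonnegative just after the indicated moves. The entries are their values in terms of the preceding regular vector.
{\small
$$
\begin{array}{l|l|l}
&P&P^*Q\\ \hline
b-a&F_6&2y+2c+2d-2z\\
c-a&F_7&2a+2c-2z\\
c+2z-b&2c&2b+2c\\
2c+d+5z-3a-b&F_4+F_8+2c+2d-4z&4a+9c+3d-6z\\[4pt]
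&Q\ (\text{row }3)&Q^*Q\\ \hline
b-a&F_7+4z&2b-2y+2c-2z\\
\Theta&F_3&c+d-2z\\
b+c-d-2z&a+d+2z&2b-2y+2c+2d-2z
\end{array}
$$}
In addition,
$$
(c-a)(R^*Qv)=2y+2d,\qquad\Theta(R_-R^*Qv)=b-2y+d+2z,\qquad\Theta(R_-P^*Qv)=c-d .
$$
Note that $c\ge a$ implies $\Theta\le0$ and $d\ge a$ on $\mathcal C$.

It follows that $b\ge a$ at a regular state reached by $P$, $Q$, $PR$ or $RR$. This settles the move $Q$.

After $Q$, a run of $R$'s begins with $R_+$ (or $R^*$), followed by $R_-,R_+,R_-$. After $P$, its first and third branches are $R_-$. Its second branch is $R_+$ if this $P$ follows $P$, and is $R_-$ if this $P$ follows $Q$ or $PR$. Every remaining $R$ is ambiguous.
\end{proof}

\subsection{Divisibility}

\begin{lemma}\label{typical}
Let the itinerary begin with $Q^J$ and continue at random. With probability tending to $1$ as $J\to\infty$, the following holds for all $n\ge J$. At most $0.103n$ of the first $n$ moves are ambiguous, and for every branch sequence allowed by Lemma \ref{branch}, all entries of $M_n$ are divisible by $2^{\lceil0.215n\rceil}$.
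\end{lemma}

\begin{proof}
The ambiguous patterns have total frequency
$$
\tfrac1{32}+\tfrac1{64}+\tfrac1{128}+\tfrac1{64}+\tfrac1{32}=\tfrac{13}{128}<0.103 .
$$
Modulo $2$, all our matrices act on $(a,b,c,d)$ alone, in a way that depends only on the move. Consider the flag
$$
\mathbb F_2^4\supset\{a+b+c+d=0\}\supset\{a=d,\ b=c\}\supset\{a=b=c=d\}\supset\{0\}.
$$
The move $R$ descends one step of this flag, and $P,Q$ descend two. The unstarred matrices $P,Q$ annihilate modulo $2$ every vector with $a=b=c=d$, whatever $z$ is.

Cut the itinerary into cycles. A cycle ends with the first $P$ or $Q$ that comes after at least three steps of descent within it. The product over a cycle is then zero modulo $2$, unless its last matrix is starred. That requires the pattern $QRQP$ or $QRQQ$, and these have total frequency $1/64$.

After $3,2,1,0$ steps of descent, the expected number of remaining moves in a cycle is $2,3,\frac72,\frac{17}4$. So factors of $2$ appear with frequency at least $\frac4{17}-\frac1{64}>0.219$. The prefix $Q^J$ has no ambiguous move and contains $\lfloor J/3\rfloor$ cycles. The lemma now follows from the strong law of large numbers.
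\end{proof}

\subsection{The matrix $Q$}

The characteristic polynomial of $Q$ is
$$
x^5-2x^4-2x^3-2x^2-4x+4=(x-3)(x^4+x^3+x^2+x-1)+1 .
$$
Modulo $3$ it has no linear or quadratic factor, so it is irreducible. By Rouch\'e's theorem, four of its roots lie in $|x|<2$. The fifth is $2.9915\ldots$, with eigenvector
$$
v_*\approx(1.369,\ 1.992,\ 1,\ 1.483,\ 0.208),
$$
which lies in the interior of $\mathcal C$. By irreducibility, no nonzero rational form vanishes at $v_*$. Also, every nonzero rational vector is cyclic for $Q$ and has a nonzero component along $v_*$.

Fix a finite set $\Phi$ of nonzero integer forms containing all the forms of this section and all margin forms, written in terms of the current vector. Call $v$ \emph{$K$-generic} if $|\varphi(v)|\ge K$ for all $\varphi\in\Phi$. For large $K$, bounded errors cannot change the signs used above. Hence Lemmas \ref{cone} and \ref{branch} apply to the actual vectors of the states for as long as these are $K$-generic, and the margins are then at least $K$.

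\section{The initial state}\label{s5}

In this section we find a state for all large $\lambda$, and show that its vector traces a nondegenerate curve.

\begin{lemma}\label{entry}
For suitable $\eta_0,L_0$ and all large complex $\lambda$, there is a state of level $4$ and type $(AB;CA)$, holomorphic in $\lambda$, with vector
$$
\bar v\log|\lambda|+O(1),\qquad\bar v=(12,20,8,20,2).
$$
\end{lemma}

\begin{proof}
Put $h=1/(2\lambda)$ and $E=\lambda+x$, with $x$ near $\phi=(1+\sqrt5)/2$. The blocks of level $2$ carry the signs
$$
A={+}{+}{+}{-},\qquad B={+}{+}{-}{+},\qquad C={-}{-}{+}{-},\qquad D={-}{-}{-}{+}.
$$
A site $+$ acts on the slope $\psi_{n+1}/\psi_n$ by $\xi\mapsto x-1/\xi$, and a site $-$ by $\xi\mapsto h^{-1}+x-1/\xi$. Choose one fixed real $G$ that makes the slopes $0,1,\phi,\infty$ finite. Then all ports are holomorphic near $(h,x)=(0,\phi)$. At that point they correspond to the slopes
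$$
\ell_A=r_B=r_D=\phi,\qquad\ell_B=1,\qquad\ell_C=\ell_D=0,\qquad r_A=r_C=\infty .
$$
The weights $\tau_A,\tau_B$ are $h^2$ times units, and $\tau_C,\tau_D$ are $h^6$ times units. At $h=0$ the ports $r_B,\ell_A$ have slopes $x$ and $(x^2-1)/(x^3-2x)$. So $[BA]$ has a simple zero in $x$ and can replace $x$ as a coordinate.

Denote blocks of level $3$ by primes. By \eqref{concat}, the weights of $A',B',C',D'$ have orders $h^4,h^8,h^8,h^{12}$. Both $[A'B']$ and $[C'A']$ equal $[BA]+O(h^2)$. At $x=\phi$, in slopes,
$$
r_{AB}-r_{DB}=(\phi-1)h^2+O(h^3),\qquad \ell_{AB}-\ell_{AC}=h^2+O(h^3).
$$
Hence $[A'B']-[C'A']$, which corresponds to the sum of these two differences, is $h^2$ times a unit.

Now make the move $R$ at $C'A'$, with new parameter $t=[D'C',A'C']=[C'A']+O(h^4)$. For $|t|\le\eta|h|^2$ we have $[A'B']\asymp h^2$. Therefore
$$
[A'C',A'B']=t-\tau_{A'}/[A'B']+O(h^4)\asymp h^2 .
$$
The blocks $A'C',D'C',A'B',D'B'$ have weights of orders $h^{12},h^{20},h^8,h^{20}$. Both triples tend to the points with slopes $0,\phi,\infty$. After the mirror, (S1)--(S3) hold if $\eta_0$ is small and $L_0$ is large.
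\end{proof}

Fix a large constant $K$ and put $K_n=K2^{n/500}$.

\begin{lemma}\label{curve}
There are $\lambda_*$ and a finite sequence of moves leading to a state, which we place at time $0$, with the following properties for $\lambda>\lambda_*$. Along the itinerary $QQQ\cdots$, every step uses row 3, and $v_n\in\mathcal C$ is $K_n$-generic. The limit $U(\lambda)=\lim Q^{-n}v_n(\lambda)$ is real analytic, and its five components are linearly independent over $\R$.
\end{lemma}

\begin{proof}
We first note a property of $Q$. Let $v$ be regular with positive smallness forms and $b>a$. Then $Q$ at least doubles $\min\{a,b,c,d\}$. The smallness forms of $Qv$ are
$$
a+d,\quad a+c+2d,\quad a+c,\quad a+2c+d-2z,\quad b-a .
$$
Moreover $(b-a)(Qv)=a+c+d-b$ and $(b-a)(Q^2v)=2(b+c-z)$. So if the smallness forms, $b-a$ and $a+c+d-b$ all exceed a large $\mu$, then $Q$ can be iterated forever. The $i$-th margin is at least $\mu-O(1)$ and is $\gtrsim2^i\mu$.

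Start from Lemma \ref{entry}. Call an itinerary \emph{admissible} if it is eventually $Q$ and, for large $|\lambda|$, all its states are regular with margins $\gtrsim2^n\log|\lambda|$. By the above, $QQQ\cdots$ is admissible.

For an admissible $w$, the limit $U_w=\lim M_n^{-1}v_n$ exists. The function $U_w-\bar v\log|\lambda|$ is bounded and harmonic near $\infty$. On the positive axis it is therefore a power series in $1/\lambda$. Let $S_w\subset\R^5$ be the span of $\bar v$ and the coefficients of this series. It equals the span of the values of $U_w$. Choose $w$ with $\dim S_w$ maximal. We claim that $S_w=\R^5$.

For large $n$ we have $M_n\bar v=\gamma_n(v_*+o(1))$ with $\gamma_n\to+\infty$. Put $w'=w_0\cdots w_{n-1}RPQQ\cdots$. We have $\Theta(v_*)\approx0.161$ and
$$
R_+v_*\approx(2.37,\,2.48,\,2.95,\,3.47,\,1),\qquad PR_+v_*\approx(7.43,\,8.07,\,9.73,\,12.38,\,2.11).
$$
So $w'$ is admissible. From time $n$ on, all margin forms of $w$ and $w'$ exceed $0.2\gamma_n\log|\lambda|$, except for $\Theta(v_n)$ in the step $R$. Put $k=\Theta(M_n\bar v)$, so that $0.15\gamma_n<k<0.17\gamma_n$. Proposition \ref{step}(ii),(iii) gives, as $\lambda\to+\infty$,
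$$
U_{w'}-U_w=\alpha(\lambda)\,M_n^{-1}R_+^{-1}\mathbf e_5+O(\lambda^{-0.2\gamma_n}),\qquad\alpha(\lambda)\asymp\lambda^{-k}.
$$
Thus the two series agree below order $k$, and at order $k$ they differ by a nonzero multiple of $M_n^{-1}R_+^{-1}\mathbf e_5$.

For large $n$, the space $S_w$ is spanned by $\bar v$ and the coefficients of order less than $k$. Hence $S_{w'}$ contains both $S_w$ and $M_n^{-1}R_+^{-1}\mathbf e_5$. By maximality, this vector lies in $S_w$ for all large $n$. But $M_n=Q^{n-n_0}M_{n_0}$ for a fixed $n_0$, and $R_+^{-1}\mathbf e_5$ is cyclic for $Q$. So $S_w=\R^5$.

Finally, take a narrow $Q$-invariant cone around $v_*$, inside $\mathcal C$, on which no form of $\Phi$ vanishes. Choose $n_1$ so that $M_{n_1}\bar v$ lies in its interior, and move the origin of time to $n_1$. For large $\lambda$, every $\varphi\in\Phi$ then satisfies $\varphi(v_n)\gtrsim2^n\log\lambda$ in absolute value.
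\end{proof}

\section{Proof of the main results}\label{s6}

In this section we exclude the couplings at which some $v_n$ fails to be generic. We use the following special case of the nondivergence theorem of Kleinbock and Margulis \cite[Theorem 5.2 and Proposition 3.2]{KM}.

\begin{thm}\label{KMthm}
For each $N$ there are $L,\alpha>0$ with the following property. Let $I'$ be an interval. Let $\mathcal H(\lambda)$ be a $5\times5$ matrix of real polynomials of degree at most $N$, invertible on the concentric interval of length $3^5|I'|$. Suppose that $\sup_{I'}\mathrm{covol}(\mathcal H(\lambda)\Gamma)\ge1$ for every nonzero subgroup $\Gamma\subset\Z^5$. Then, for all $\eps>0$,
$$
\big|\{\lambda\in I':\ \|\mathcal H(\lambda)\xi\|<\eps\text{ for some }\xi\in\Z^5\setminus\{0\}\}\big|\le L\eps^\alpha|I'| .
$$
\end{thm}

\subsection{Exclusion of couplings}

Fix a compact interval $I\subset(\lambda_*,\infty)$ on which the Wronskian of the components of $U$ does not vanish. Fix a large $J$, and an itinerary that begins with $Q^J$ and satisfies the conclusion of Lemma \ref{typical}.

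Call $\lambda\in I$ \emph{$n$-good} if $v_i(\lambda)$ is defined and $K_i$-generic for all $i\le n$. In that case $v_{n+1}$ is defined too. By Lemma \ref{curve}, every $\lambda\in I$ is $(J-1)$-good. Let $\mathcal B_n$ be the set of $\lambda\in I$ that are $(n-1)$-good but not $n$-good.

Let $L_1\ge2$ bound the norms of all our matrices and their inverses, and put $U_n=M_n^{-1}v_n$. Then
\begin{equation}\label{incr}
U_{i+1}-U_i=O(L_1^ie^{-K_i}).
\end{equation}

\begin{lemma}\label{disc}
Let $\lambda_1$ be $j$-good. Then $U_j$ extends to a bounded harmonic function on $|\lambda-\lambda_1|<\eta L_1^{-j}$. The derivatives of $U_j-U$ at $\lambda_1$, up to any fixed order, tend to $0$ uniformly as $\min\{j,J\}\to\infty$.
\end{lemma}

\begin{proof}
We show by induction that on the disc of radius $\eta L_1^{-i}$ the $i$-th state is holomorphic in $\lambda$ and $\varphi(v_i)$ varies by less than $1$ for all $\varphi\in\Phi$.

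If this holds up to $i$, the same branch applies throughout the $i$-th disc, and \eqref{incr} holds there. The function $U_{i+1}-U_i$ is harmonic. On the next disc, its derivatives of order $k$ are therefore $\lesssim\eta^{-k}L_1^{(k+1)i}e^{-K_i}$. Summing with $k=1$, the variation of $v_{i+1}$ on that disc is $\lesssim\eta+\sum_iL_1^{2i}e^{-K_i}$. This is small if $\eta$ is small and $K$ is large, which closes the induction.

The same estimates hold along $QQQ\cdots$, and the two constructions agree before time $J$. Summing the tails gives the last assertion.
\end{proof}

\begin{prop}\label{measure}
There is $\eta>0$ such that $|\mathcal B_n|\lesssim2^{-\eta n}$ for $n\ge J$, uniformly in the itinerary.
\end{prop}

\begin{proof}
Put $j=\lceil\sqrt n\,\rceil$. Cut $I$ into intervals of length $l\asymp2^{-n/10000}$. Let $I'$ be one of them that contains a point $\lambda_1\in\mathcal B_n$. It lies well inside the disc of Lemma \ref{disc}.

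Let $p$ be the Taylor polynomial of $U_j$ at $\lambda_1$, of a large fixed degree $N\ge10$. On $I'$,
$$
\|U_j-p\|\le(e^{O(\sqrt n)}l)^{N+1}\le L_1^{-n}.
$$
By \eqref{incr}, also $\|U_n-U_j\|\le L_1^{-n}$ on $\mathcal B_n\cap I'$.

So each $\lambda\in\mathcal B_n\cap I'$ satisfies $|\varphi M_np(\lambda)|\le K_n+O(1)$ for some $\varphi\in\Phi$. By Lemmas \ref{branch} and \ref{typical}, there are at most $2^{0.103n}$ possible matrices $M_n$, and $\xi=2^{-\lceil0.215n\rceil}\varphi M_n$ is a nonzero integer form. Thus
\begin{equation}\label{sub}
|\xi p(\lambda)|\le L2^{-0.213n}
\end{equation}
for one of $O(2^{0.103n})$ forms $\xi$. For each $\xi$, the solutions of \eqref{sub} in $I'$ form a bounded number of intervals. Put $\varrho=2^{-0.105n}$.

\smallskip\noindent\emph{Short intervals.}
Those shorter than $\varrho$ have total length $\lesssim2^{-0.002n}$. Summing over all $I'$ gives $O(2^{-0.0019n})$.

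\smallskip\noindent\emph{Long intervals.}
On an interval of length at least $\varrho$, Markov's inequality gives $\xi p^{(i)}\lesssim2^{-0.213n}\varrho^{-i}$. Define
$$
\mathcal H(\lambda)\xi=2^{0.212n}\big(\varrho^i\,\xi p^{(i)}(\lambda)\big)_{0\le i\le4}.
$$
Then $\|\mathcal H(\lambda)\xi\|\lesssim2^{-0.001n}$ on these intervals.

We check the hypotheses of Theorem \ref{KMthm}. By Lemma \ref{disc}, the $N$-jet of $p$ at $\lambda_1$ is close to that of $U$. So $\mathcal H$ is invertible on the enlarged interval.

Let $\xi_1,\dots,\xi_k$ be orthonormal forms. The Wronskian of $U$ does not vanish, so at any point of $I$ the span of the $\xi_iU$ has a basis with distinct vanishing orders in $\{0,\dots,4\}$. Hence the Wronskian of $\xi_1U,\dots,\xi_kU$ vanishes to order at most $k(5-k)\le6$. By compactness, one of its derivatives of order at most $6$ is bounded below, uniformly in the point and the forms. The same is then true for $p$ at $\lambda_1$. So the Wronskian of $\xi_1p,\dots,\xi_kp$ has supremum $\gtrsim l^6$ on $I'$.

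A subgroup $\Gamma\subset\Z^5$ of rank $k$ has covolume at least $1$. Using the first $k$ coordinates of $\mathcal H$, we get
$$
\sup_{I'}\mathrm{covol}(\mathcal H\Gamma)\gtrsim2^{0.212kn}\varrho^{k(k-1)/2}l^6\ge(2^{0.212n}\varrho^2)^k\,l^6\gtrsim2^{0.0014n}.
$$
By Theorem \ref{KMthm}, the long intervals cover at most a fraction $O(2^{-0.001\alpha n})$ of $I'$.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{main}]
The exchange $A\leftrightarrow D$, $B\leftrightarrow C$ preserves $\nu$ and reverses the sign of $V_\omega$. So we may assume $\lambda>0$. By Lemma \ref{curve}, the Wronskian of $U$ has only isolated zeros. It therefore suffices to treat almost every $\lambda$ in an interval $I$ as above.

Condition on the marked turn of Lemma \ref{curve} occurring at the bond $(0,1)$, and on the itinerary beginning with $Q^J$. This event has positive probability. For large $J$, the conclusion of Lemma \ref{typical} holds with conditional probability at least $1/2$. For each such itinerary, Proposition \ref{measure} gives $|\bigcup_n\mathcal B_n|\lesssim2^{-\eta J}$.

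By Fubini's theorem, every $\lambda\in I$ outside a set of measure $O(2^{-\eta J})$ has the following property: the set $\Omega_\lambda$ of those $\omega$ for which $\lambda$ is $n$-good for all $n$ has positive measure. Letting $J\to\infty$, we find such a set $\Omega_\lambda$ for almost every $\lambda\in I$.

For $\omega\in\Omega_\lambda$, Proposition \ref{eigen} gives a normalized eigenfunction with $\|\psi\|^2_{\Lambda_{n+1}\setminus\Lambda_n}\lesssim e^{-K_n}$. Since $|\Lambda_{n+1}|\lesssim4^n$ and $K_n=K2^{n/500}$, it satisfies \eqref{decay} with $x=0$, with constants independent of $\omega$. By the ergodic theorem, for almost every $\omega$ the set $Z_\omega$ of shifts that take $\omega$ into $\Omega_\lambda$ has density $\nu(\Omega_\lambda)>0$.

A normalized function satisfying \eqref{decay} has more than half of its mass within a bounded distance of $x$. So it can serve for only boundedly many $x$. The eigenvalues of $H_{\lambda,\omega}$ are simple, hence there are infinitely many of them.
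\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Since $\Pi_\omega\ne0$ almost surely, stationarity gives $\int\langle\delta_0,\Pi_\omega\delta_0\rangle\,d\nu>0$. The closure of the set of eigenvalues is almost surely constant, and a fixed energy is almost surely not an eigenvalue \cite{CL}. So this closure has no isolated points. It is nowhere dense because the spectrum has measure zero \cite{Le,LTWW}.
\end{proof}

\end{document}
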